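\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}

\newcommand{\AdS}{\mathbf H^{2,1}}
\newcommand{\Ein}{\mathbf{Ein}^{1,1}}
\newcommand{\Rp}{\mathbf{RP}^1}
\newcommand{\Cp}{\mathbf{CP}^1}
\newcommand{\HH}{\mathbb H}
\newcommand{\I}{\mathrm I}
\newcommand{\II}{\mathrm{II}}
\newcommand{\III}{\mathrm{III}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\WP}{\mathrm{WP}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Div}{\operatorname{div}}
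\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\d}{\mathrm d}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Loewner energy in anti-de Sitter space]{Loewner energy and renormalized volume from maximal surfaces in anti-de Sitter space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the Loewner energy of a circle homeomorphism from the maximal surface that its graph bounds in anti-de Sitter $3$-space. This surface carries a complex Liouville action with exactly one critical point vanishing at infinity, and the Loewner energy is $2/\pi$ times the real part of the critical value. It follows that the Loewner energy is at most $2/\pi$ times the renormalized area, and this constant is optimal. For closed surfaces, the same action computes the renormalized volume of a quasi-Fuchsian manifold inside the anti-de Sitter manifold with the same parameters. We bound this volume by the logarithm of the area of the maximal surface, through two inequalities for the Weil--Petersson distance that are exact to leading order at the Fuchsian locus.
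\end{abstract}

\maketitle

\section{Introduction}

A quasisymmetric homeomorphism $\varphi$ of $\Rp$ defines a curve at infinity in two geometries. Conformal welding turns it into a Jordan curve in $\Cp=\partial_\infty\mathbf H^3$, while its graph is a positive curve in the boundary $\Ein=\Rp\times\Rp$ of the anti-de Sitter space $\AdS$. When $\varphi$ conjugates two cocompact Fuchsian groups, these constructions give the quasi-Fuchsian manifolds of Lipman Bers and the globally hyperbolic manifolds of Geoffrey Mess \cite{Mess}.

The basic invariant on the hyperbolic side is the {\em Loewner energy} $I^L(\varphi)$. Yilin Wang \cite{W19} identified it with the universal Liouville action of Leon Takhtajan and Lee-Peng Teo \cite{TT06}. It is therefore a K\"ahler potential for the Weil--Petersson metric, and is finite exactly for {\em Weil--Petersson} homeomorphisms. It was expressed as a renormalized volume in $\mathbf H^3$ by Martin Bridgeman, Kenneth Bromberg, Franco Vargas Pallete and Wang \cite{BBVW}.

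Less is known on the anti-de Sitter side. Wang \cite{W25} proposed to treat welding as a correspondence between the two geometries. Shuo Fan, Fredrik Viklund and Wang \cite{FVW} gave expressions of $I^L$ in terms of $\varphi$ alone. Fran\c cois Labourie, J\'er\'emy Toulisse and Wang \cite{LTW} built a $\mathcal W$-volume in $\AdS$ and a Liouville action for positive curves, without relating them to $I^L$. The closest result to ours is due to Farid Diaf, Alex Moriani, Rym Sma\"i, Graham Smith and Enrico Trebeschi \cite{DMSST}. In analogy with a theorem of Christopher Bishop \cite{Bis}, they proved that $I^L(\varphi)$ is finite if and only if the maximal surface $\Sigma$ bounded by the graph of $\varphi$ has finite {\em renormalized area}
\[
\cA(\Sigma)=\int_\Sigma\Vert\II\Vert^2\,\vol_\Sigma\ .
\]

\medskip
The purpose of this paper is to compute the value of $I^L(\varphi)$ from the geometry of $\Sigma$, and to deduce sharp comparisons between the two geometries.

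\bigskip
\noindent{\sc A complex Liouville action.}
For a timelike surface in $\AdS$, the first fundamental form at infinity used in \cite{LTW} is a multiple of $\I+2\II+\III$. On the spacelike surface $\Sigma$ we use instead the complex metric
\[
\mathsf g=\I+2i\,\II-\III\ .
\]
If $\pm\lambda$ are the principal curvatures of $\Sigma$, then $\mathsf g$ has area form $m$ and curvature form $-\nu$, where
\[
m=(1+\lambda^2)\vol_\Sigma\ ,\qquad \nu=(1-\lambda^2)\vol_\Sigma\ .
\]
Let $\star$ be the Hodge star of $\mathsf g$ (see paragraph \ref{ss:metric}). The {\em Liouville action} of a complex valued function $U$ is
\begin{equation}\label{eq:action}
\cS(U)=\int_\Sigma \tfrac14\,\d U\wedge\star\d U+e^Um-(1+U)\,\nu\ .
\end{equation}
Its critical points are the solutions of the {\em Liouville equation}
\begin{equation}\label{eq:liouville}
\d\star\d U=2\,(e^Um-\nu)\ .
\end{equation}
Both involve only the first two fundamental forms of $\Sigma$. Observe that $\cS(0)=\cA(\Sigma)$. Our main result is the following.

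\begin{theo}\label{theo:A}
Let $\varphi$ be a Weil--Petersson homeomorphism and $\Sigma$ its maximal surface. Equation \eqref{eq:liouville} has exactly one solution $U$ tending to $0$ at infinity. The integral $\cS(U)$ converges absolutely, and
\[
I^L(\varphi)=\frac2\pi\,\Re\cS(U)\ .
\]
\end{theo}

The metric $e^U\mathsf g$ is a {\em Bers metric} in the sense of Francesco Bonsante and Christian El Emam \cite{BE,EE}. The idea of uniformizing complex metrics by simultaneous uniformization is theirs, and we use it to construct $U$. The work here lies in the uniqueness of $U$ and in the computation of its action.

We then write $\cS(0)-\Re\cS(U)$ as the integral of a nonnegative density, and obtain a sharp form of one implication in \cite{DMSST}.

\begin{theo}\label{theo:B}
For every Weil--Petersson homeomorphism $\varphi$,
\[
I^L(\varphi)\leq\frac2\pi\,\cA(\Sigma)\ ,
\]
with equality if and only if $\varphi$ is a M\"obius map. The constant $2/\pi$ is optimal.
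\end{theo}

\bigskip
\noindent{\sc Closed surfaces.}
Let $S$ be a closed oriented surface of genus at least $2$, and let $X,Y$ be two points of its Teichm\"uller space. Denote by $V_R(X,Y)$ the renormalized volume of the quasi-Fuchsian manifold with conformal boundary $X\sqcup\overline Y$, normalized to vanish when $X=Y$. Denote by $\Sigma_{X,Y}$ the closed maximal surface in the anti-de Sitter manifold with left and right metrics $X$ and $Y$.

\begin{theo}\label{theo:C}
Let $e^U\mathsf g$ be the Bers metric of $\Sigma_{X,Y}$. Then $V_R(X,Y)=\frac12\Re\cS(U)$, the integral being taken over $\Sigma_{X,Y}$.
\end{theo}

The proof of Theorem \ref{theo:B} then gives $V_R\leq\frac12\cA$. On closed surfaces this linear bound improves to a logarithmic one. We normalize the Weil--Petersson metric so that the norm of a harmonic Beltrami differential is its $L^2$ norm for the hyperbolic area.

\begin{theo}\label{theo:D}
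Let $a=2\pi|\chi(S)|$. For all $X$ and $Y$,
\[
\exp\left(\frac{2V_R(X,Y)}{a}\right)\ \leq\ \cosh\left(\frac{d_\WP(X,Y)}{\sqrt a}\right)\ \leq\ 1+\frac{\cA(\Sigma_{X,Y})}{a}\ .
\]
\end{theo}

Near the Fuchsian locus, all three terms exceed $1$ by the same amount to leading order (Proposition \ref{pro:small}). We make no claim of optimality at large distances.

The first inequality refines the upper bound in Jeffrey Brock's comparison of volume and Weil--Petersson distance \cite{Bro}. The known explicit form of that bound is $V_R\leq\frac32\sqrt a\,d_\WP$, due to Jean-Marc Schlenker \cite{Sch}; see \cite{BB} for this normalization. The second inequality is an explicit counterpart, for the area, of the exponential lower bound on anti-de Sitter volumes of Bonsante, Andrea Seppi and Andrea Tamburelli \cite{BST}. As a by-product, the constant in the inequality of Brock and Bromberg \cite{BB} is divided by three.

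\begin{coro}\label{coro:E}
The mapping torus of a pseudo-Anosov map $\psi$ of $S$ has hyperbolic volume at most $\frac12\sqrt a\,\inf_Xd_\WP(X,\psi X)$.
\end{coro}

Our proof of the first inequality uses the isoperimetric profile. The link between its asymptotics and $V_R$ was found by Vargas Pallete and Celso Viana \cite{VV}. The use of the second variation to control a profile goes back to Christophe Bavard and Pierre Pansu \cite{BP}.

\tableofcontents

\section{The Liouville equation on a maximal surface}

\subsection{Maximal surfaces}\label{ss:max}
Let $\HH$ and $\HH^*$ be the upper and lower half-planes. We recall the following facts from \cite{BS,KS07}. The graph of an orientation-preserving quasisymmetric homeomorphism $\varphi$ bounds a unique complete maximal spacelike disk $\Sigma$. Let $J$ be its complex structure and $B$ its shape operator, with eigenvalues $\pm\lambda$. Then $\sup\lambda<1$, the curvature of $\I$ is $\lambda^2-1$, and $B$ satisfies the Codazzi equation. The two {\em Gauss maps} $\zeta_L,\zeta_R:\Sigma\to\HH$ are orientation-preserving harmonic diffeomorphisms. They pull back the hyperbolic metric to
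\[
h=\I\big((1+JB)\,\cdot,(1+JB)\,\cdot\big)\quad\text{and}\quad \I\big((1-JB)\,\cdot,(1-JB)\,\cdot\big)
\]
respectively, and $\zeta_R\circ\zeta_L^{-1}$ is a quasiconformal extension of $\varphi$.

These two metrics, the metric $\I$ and the hyperbolic metric conformal to $\I$ are all bi-Lipschitz equivalent. Norms, balls $D(x,r)$ and $L^p$ spaces on $\Sigma$ refer to $h$. The form $\II$ is the real part of a holomorphic quadratic differential. By elliptic regularity for the Gauss equation, all covariant derivatives of $B$ are bounded in terms of $\sup\lambda$, and the mean value inequality gives
\begin{equation}\label{eq:mean}
\lambda^2(x)\leq C\int_{D(x,1)}\lambda^2\ .
\end{equation}
If $\varphi$ is Weil--Petersson, then $\cA(\Sigma)=2\int\lambda^2\vol_\Sigma$ is finite by \cite[Theorem B]{DMSST}. Thus $B$ and $\nabla B$ tend to $0$ at infinity.

We often use Stokes' formula in the following form: on a complete surface, $\int\d\eta=0$ whenever the $1$-form $\eta$ and its differential are integrable.

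\subsection{The complex metric}\label{ss:metric}
Let $e$ be a $(1,0)$-form with $\I=e\bar e$, and let $\varpi$ be the real $1$-form such that $\d e=i\varpi\wedge e$. Write $e\circ JB=b\,\bar e$, so that $|b|=\lambda$, and put
\[
\alpha=e+b\,\bar e\ ,\qquad\beta=\bar e-\bar b\,e\ .
\]
Then $\alpha\beta=\mathsf g$, while $\alpha\bar\alpha$ and $\beta\bar\beta$ are the two pulled back hyperbolic metrics. We have
\[
\tfrac i2\,\alpha\wedge\beta=m\ ,\qquad \tfrac i2\,\alpha\wedge\bar\alpha=-\tfrac i2\,\beta\wedge\bar\beta=\nu\ ,
\]
and the Codazzi and Gauss equations read
\begin{equation}\label{eq:structure}
\d\alpha=i\varpi\wedge\alpha\ ,\qquad\d\beta=-i\varpi\wedge\beta\ ,\qquad\d\varpi=-\nu\ .
\end{equation}
The Hodge star is the complex linear map defined by $\star\alpha=-i\alpha$ and $\star\beta=i\beta$. For a function $U$ we write $\d U=U_\alpha\alpha+U_\beta\beta$. Expanding, we find
\begin{equation}\label{eq:coercive}
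\Re\big(\d\bar U\wedge\star\d U\big)=2\big(|U_\alpha|^2+|U_\beta|^2\big)\,\nu\ .
\end{equation}
In particular $\d\star\d$ is strongly elliptic.

\subsection{Decaying solutions}
In this paragraph $\varphi$ is Weil--Petersson. A {\em decaying solution} is a smooth solution of \eqref{eq:liouville} tending to $0$ at infinity.

\begin{lemma}[\sc Integrability]\label{lem:L1}
If $U$ is a decaying solution, then $\d U$ tends to $0$ at infinity, and $U$ and $\d U$ belong to $L^1$.
\end{lemma}

\begin{proof}
Interior elliptic estimates show that $\d U$ tends to $0$ and that $\nabla^2U$ is bounded. The coefficients of $\nu^{-1}\d\star\d-\Delta_h$ are $O(|B|+|\nabla B|)$. Hence
\[
\Delta_hU-2U=F\ ,\qquad |F|\leq C\lambda^2+\epsilon\,\big(|U|+|\nabla U|+|\nabla^2U|\big)\ ,
\]
where the function $\epsilon$ tends to $0$ at infinity.

Let $r$ be the distance to a base point and $\kappa=\min(1,e^{-\frac32(r-R)})$. This weight and its gradient are integrable, and $\Delta_h\kappa\leq\frac34\kappa$ as a distribution. Pairing Kato's inequality $\Delta_h|U|\geq2|U|-|F|$ with $\kappa$ gives
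\[
\int\kappa|U|\leq\tfrac45\int\kappa|F|\ .
\]
Let $\Psi(x)$ be the $W^{2,2}$ norm of $U$ on $D(x,1)$. It is a bounded function, and
\[
\Psi(x)\leq C\Vert U\Vert_{L^1(D(x,2))}+C\Vert F\Vert_{L^2(D(x,2))}\ .
\]
The weight $\kappa$ varies by a bounded factor on balls of radius $3$, so that
\[
\int\kappa\Psi\leq C\int\kappa(x)\,\Vert F\Vert_{L^2(D(x,2))}\ .
\]
Covering $D(x,2)$ by balls of radius $\frac12$, we see that the $W^{2,2}$ norm of $U$ on $D(x,2)$ is at most $C\int_{D(x,3)}\Psi$. Together with \eqref{eq:mean}, this gives
\[
\int\kappa\Psi\leq C\cA(\Sigma)+\int\epsilon_1\kappa\Psi\ ,
\]
where $C$ and $\epsilon_1$ do not depend on $R$, and $\epsilon_1$ is bounded and tends to $0$ at infinity. Since $\epsilon_1\leq\frac12$ outside a compact set, $\int\kappa\Psi$ is bounded independently of $R$. Letting $R$ go to infinity shows that $\Psi$ is integrable.
\end{proof}

It follows that $\cS(U)$ converges absolutely for a decaying solution.

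\begin{proposition}\label{pro:deficit}
Let $U=u+i\theta$ be a decaying solution. Then $\int(e^Um-\nu)=0$, and
\begin{align}
\Re\cS(U)&=-\int u\,\Re(e^U)\,m-\frac12\int\big(|U_\alpha|^2+|U_\beta|^2\big)\nu\ ,\label{eq:real}\\
\cA(\Sigma)-\Re\cS(U)&=\int\big(1-(1-u)e^u\cos\theta\big)m+\frac12\int\big(|U_\alpha|^2+|U_\beta|^2\big)\nu\ .\label{eq:deficit}
\end{align}
The same holds on a closed quotient of a maximal disk, for any solution such that $e^U$ descends to the quotient.
\end{proposition}

\begin{proof}
Integrating \eqref{eq:liouville} against $1$ and against $u$ gives $\int(e^Um-\nu)=0$ and
\[
\frac12\int\d u\wedge\star\d U=-\int u\,(e^Um-\nu)\ .
\]
Now $\frac14\d U\wedge\star\d U=\frac12\d u\wedge\star\d U-\frac14\d\bar U\wedge\star\d U$. Inserting this in \eqref{eq:action} and using \eqref{eq:coercive} gives \eqref{eq:real}. Finally $\cA(\Sigma)=\int(m-\nu)=\int(1-\Re e^U)\,m$, which gives \eqref{eq:deficit}.
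\end{proof}

\section{The welding solution}

\subsection{Differential forms on a product of disks}\label{ss:forms}
Let $\varphi$ be quasisymmetric. Let $f:\HH\to D_+$ and $g:\HH^*\to D_-$ be conformal maps onto the two sides of a quasicircle through $\infty$, with $g^{-1}\circ f=\varphi$ on $\Rp$. Write the hyperbolic metrics of $D_\pm$ as $e^{2\rho_+}|\d z|^2$ and $e^{2\rho_-}|\d w|^2$, and let $\omega_\pm$ be their area forms. On $D_+\times D_-$ we define
\[
u=\log\frac4{|z-w|^2}-\rho_+-\rho_-\ ,\qquad\Omega=-2i\,\frac{\d z\wedge\d w}{(z-w)^2}\ ,
\]
as well as $P=u_z\,\d z$ and $Q=u_w\,\d w$. These four objects are invariant under M\"obius changes of coordinate.

Lavrentiev's inequality \cite{Lav} says that the conformal radii of two disjoint simply connected domains, at $z$ and $w$, have product at most $|z-w|^2$. Since these radii are $2e^{-\rho_\pm}$, it reads
\begin{equation}\label{eq:lav}
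u\leq0\ .
\end{equation}

We shall compute with the forms
\[
Z=\frac{\d z}{z-w}\ ,\qquad W=\frac{\d w}{w-z}\ ,\qquad\Gamma_\pm=-\partial\rho_\pm\ .
\]
They satisfy $P=\Gamma_+-Z$ and $Q=\Gamma_--W$. Moreover $\Omega=2iZ\wedge W=2i\,\d Z=-2i\,\d W$ and $2i\,\d\Gamma_\pm=\omega_\pm$. Therefore
\begin{equation}\label{eq:dP}
2i\,\d P=\omega_+-\Omega\ ,\qquad 2i\,\d Q=\omega_-+\Omega\ .
\end{equation}

\subsection{Existence}
We embed $\Sigma$ in $D_+\times D_-$ by $z=f\circ\zeta_L$ and $w=g\circ\bar\zeta_R$, and we keep the same names for the restrictions of the objects above. On $\Sigma$, the form $\d z$ is a multiple of $\alpha$, the form $\d w$ is a multiple of $\beta$, and $\omega_\pm=\pm\nu$. The {\em Bers metric} is
\begin{equation}\label{eq:bers}
e^U\mathsf g=-\frac{4\,\d z\,\d w}{(z-w)^2}\ .
\end{equation}
Equivalently, $\Omega=e^Um$. This defines $U$ up to a constant in $2\pi i\mathbb Z$. We call $U$ the {\em welding solution}.

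\begin{proposition}\label{pro:welding}
We have $\Re U=u$ and $\d U=2(P+Q)$, and $U$ solves \eqref{eq:liouville}.
\end{proposition}

\begin{proof}
Write $\alpha=e^{\rho_++i\psi_+}\d z$ and $\beta=e^{\rho_-+i\psi_-}\d w$. Then
\[
U=\log\frac{-4}{(z-w)^2}-(\rho_++i\psi_++\rho_-+i\psi_-)\ ,
\]
and $\Re U=u$. A real $1$-form is determined by its wedge product with $\alpha$, and also by its wedge product with $\beta$. Hence \eqref{eq:structure} gives
\begin{equation}\label{eq:connection}
\pm i\varpi=\bar\partial\rho_\pm-\partial\rho_\pm+i\,\d\psi_\pm\ .
\end{equation}
Adding these two equations, we get $\d(\rho_++i\psi_++\rho_-+i\psi_-)=-2(\Gamma_++\Gamma_-)$. Thus $\d U=2(P+Q)$ and $\star\d U=-2i(P-Q)$. Equation \eqref{eq:liouville} now follows from \eqref{eq:dP}.
\end{proof}

\begin{lemma}[\sc Compactness]\label{lem:compact}
Let $(\Sigma_n,x_n)$ be pointed maximal disks as in paragraph \ref{ss:max}, with $\sup_n\sup\lambda_n<1$. Assume that $\lambda_n$ tends to $0$ uniformly on $D(x_n,R)$ for every $R$. Then the welding solutions satisfy $e^{U_n(x_n)}\to1$.
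\end{lemma}

\begin{proof}
Up to isometries of $\AdS$, both Gauss maps send $x_n$ to $i$. The maps $F_n=\zeta_R\circ\zeta_L^{-1}$ are then uniformly quasiconformal and fix $i$. The derivatives of the shape operators are uniformly bounded, so the pullbacks of the hyperbolic metric by $F_n$ converge smoothly to the hyperbolic metric on compact sets. After extracting a subsequence and composing with a rotation, $F_n$ converges to the identity, smoothly on compact sets and uniformly on the closed disk.

By compactness of quasiconformal maps and uniqueness of welding, the maps $f_n$ and $g_n$, suitably normalized, converge to the identity on compact sets. Hence $\Omega/\nu$ tends to $1$ at $x_n$, and so does $m/\nu$. This applies to every subsequence, which proves the lemma.
\end{proof}

Let $\varphi$ be Weil--Petersson. The lemma, applied to sequences leaving every compact set of $\Sigma$, shows that $e^U$ tends to $1$ at infinity. Since complements of balls are connected, one determination of $U$ is a decaying solution. We use this determination from now on.

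\subsection{Uniqueness}

\begin{proposition}\label{pro:unique}
If $\varphi$ is Weil--Petersson, the welding solution is the only decaying solution.
\end{proposition}

\begin{proof}
Let $U$ be any decaying solution.

\medskip
\noindent{\sc First step:} a developing map. Put $\alpha_U=e^{U/2}\alpha$, $\beta_U=e^{U/2}\beta$ and $\tau=i\varpi-\frac i2\star\d U$. Equations \eqref{eq:structure} and \eqref{eq:liouville} become
\[
\d\alpha_U=\tau\wedge\alpha_U\ ,\qquad\d\beta_U=-\tau\wedge\beta_U\ ,\qquad\d\tau=\tfrac12\,\alpha_U\wedge\beta_U\ .
\]
These are the integrability conditions for a map $G:\Sigma\to\mathsf{PSL}_2(\mathbb C)$ with
\[
G^{-1}\d G=\frac12\begin{pmatrix}-\tau&\alpha_U\\ \beta_U&\tau\end{pmatrix}\ .
\]
A rotation of the coframe $e$ multiplies $G$ on the right by a diagonal matrix. The differential of the map $(x,t)\mapsto G(x)\cdot t$ to $\Cp$ is
\begin{equation}\label{eq:riccati}
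\partial_t(G\cdot t)\,\Big(\d t+\tfrac12\alpha_U-t\,\tau-\tfrac12t^2\beta_U\Big)\ .
\end{equation}
The maps $z_U=G\cdot0$ and $w_U=G\cdot\infty$ are local diffeomorphisms. Their differentials are multiples of $\alpha$ and $\beta$ respectively, and they satisfy \eqref{eq:bers}.

\medskip
\noindent{\sc Second step:} closing up the sphere. Let $(r,\vartheta)$ be polar coordinates for $h$, let $D_R=\{r\leq R\}$, and let $s$ be the arclength on $\partial D_R$. Near $\partial D_R$, rotate the coframe so that $\alpha=\d r+i\sinh r\,\d\vartheta$. Then $\varpi=-\cosh r\,\d\vartheta$. Since $U$, $\d U$ and $\lambda$ tend to $0$, we have along $\partial D_R$, uniformly as $R$ goes to infinity,
\[
\alpha_U=(i+o(1))\,\d s\ ,\qquad\beta_U=(-i+o(1))\,\d s\ ,\qquad\tau=(-i+o(1))\,\d s\ .
\]
Let $t$ vary in $[0,\infty]$ and put $\sigma=2t/(1+t)\in[0,2]$. On the cylinder $[0,2]\times\partial D_R$, the differential \eqref{eq:riccati} equals
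\[
\partial_\sigma(G\cdot t)\,\big(\d\sigma+(i+o(1))\,\d s\big)\ .
\]
The first factor is the derivative of a M\"obius map. Thus, for large $R$, the map $G\cdot t$ is an immersion of the closed cylinder. It is $(1+o(1))$-quasiconformal in the coordinate $\sigma+is$.

Glue $D_R$ to the cylinder along $\sigma=0$, and a copy of $D_R$ with the opposite orientation along $\sigma=2$. The result is an oriented sphere. The maps $z_U$, $G\cdot t$ and $w_U$ define a continuous map $T^U_R$ from this sphere to $\Cp$, which is an orientation-preserving immersion on each of the three closed pieces. It is therefore a local homeomorphism, hence a covering, hence a homeomorphism.

\medskip
\noindent{\sc Final step.} Let $V$ be another decaying solution. The homeomorphism $T_R^U\circ(T_R^V)^{-1}$ of $\Cp$ is piecewise smooth. It is conformal on the images of the two disks, and thus $(1+o(1))$-quasiconformal. It sends $z_V(x)$ to $z_U(x)$ and $w_V(x)$ to $w_U(x)$ for all $x$ in $D_R$. Along a sequence of radii, it therefore converges to a M\"obius map sending $(z_V,w_V)$ to $(z_U,w_U)$. By \eqref{eq:bers} we get $e^U=e^V$, and so $U=V$.
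\end{proof}

\section{The Loewner energy}

\subsection{The critical value}
Let $\varphi$ be Weil--Petersson and let $U$ be the welding solution. We may assume that $\varphi$, $f$ and $g$ fix $\infty$. We use the formula of \cite[Theorem 1.1]{W19}:
\begin{equation}\label{eq:wang}
I^L(\varphi)=\frac1\pi\int_\HH\left|\frac{f''}{f'}\right|^2\d x\,\d y+\frac1\pi\int_{\HH^*}\left|\frac{g''}{g'}\right|^2\d x\,\d y\ .
\end{equation}
Put $\zeta_+=\zeta_L$, $\zeta_-=\bar\zeta_R$ and $y_\pm=\Im\zeta_\pm$. Define on $\Sigma$
\[
N_+=\frac{f''}{2f'}\,\d\zeta_+\ ,\qquad N_-=\frac{g''}{2g'}\,\d\zeta_-\ ,\qquad K_\pm=\frac{\d\zeta_\pm}{2iy_\pm}\ ,
\]
\[
p_+=\frac{2iy_+f'}{z-w}\ ,\qquad p_-=\frac{2iy_-g'}{w-z}\ ,\qquad\eta=\d\arg(z-w)\ .
\]
Then $\Gamma_\pm=K_\pm+N_\pm$, $Z=p_+K_+$ and $W=p_-K_-$.

\begin{lemma}\label{lem:L2}
The forms $Z$ and $W$ are bounded. There are determinations of $\log p_\pm$ that tend to $0$ at infinity and belong to $L^2$. The forms $N_\pm$, $\d\log p_\pm$ and $\eta$ are closed and belong to $L^2$.
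\end{lemma}

\begin{proof}
By \eqref{eq:wang}, the forms $N_\pm$ are $L^2$ holomorphic forms on the half-planes. They are therefore closed, and their hyperbolic norms tend to $0$ at infinity. We have
\[
(p_+-1)K_+=N_+-P\ ,\qquad(p_--1)K_-=N_--Q\ ,
\]
and the norms of $K_\pm$ are bounded above and below. By Lemma \ref{lem:L1} and Proposition \ref{pro:welding}, the functions $p_\pm-1$ belong to $L^2$ and tend to $0$. This gives the first two assertions.

Differentiating the definition of $p_+$ gives
\[
\d\log p_+=\bar K_+-W+N_++P\ .
\]
Choose the coframe so that $\alpha=2K_+$. Equation \eqref{eq:bers} says that $4ZW=e^U\alpha\beta$, so $2W=e^Up_+^{-1}\beta$. As $\beta-\bar\alpha=O(\lambda)$, we get
\[
|W-\bar K_+|\leq C\big(|U|+|p_+-1|+\lambda\big)\ .
\]
Hence $\d\log p_+$ is in $L^2$. The same argument applies to $p_-$. Finally, $\eta=\Im(2N_+-\d\log p_+)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:A}]
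It only remains to compute $\Re\cS(U)$. For a complex $1$-form or function $\xi$, write $\xi=\xi'+i\xi''$ for its real and imaginary parts. For a $1$-form put $\xi^\sharp=\xi'\wedge\xi''=\frac i2\,\xi\wedge\bar\xi$. If $\xi_1\wedge\xi_2=0$, then $\xi_1'\wedge\xi_2''=\xi_2'\wedge\xi_1''$, and so
\begin{equation}\label{eq:sharp}
(\xi_1+\xi_2)^\sharp=\xi_1^\sharp+2\,\xi_1'\wedge\xi_2''+\xi_2^\sharp\ .
\end{equation}
Since $\zeta_-$ reverses the orientation, equations \eqref{eq:real} and \eqref{eq:wang} read
\[
\Re\cS(U)=\int_\Sigma\Lambda\ ,\qquad\frac\pi2\,I^L(\varphi)=\int_\Sigma2\big(N_+^\sharp-N_-^\sharp\big)\ ,
\]
where $\Lambda=-u\Re\Omega-2P^\sharp+2Q^\sharp$. We compare the two integrands by computing $T=2(\Gamma_+^\sharp-\Gamma_-^\sharp)$ in two ways. Let $k=\log p_+-\log p_-$. Then
\[
\d k'=2(\Gamma_+'-\Gamma_-')\ ,\qquad\d k''=2(N_+''-N_-'')\ .
\]

We first use $\Gamma_+=P+Z$ and $\Gamma_-=Q+W$. We have $\eta=Z''+W''$ and $\Re\Omega=-2(Z'\wedge W''-W'\wedge Z'')$. Therefore
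\[
Z^\sharp-W^\sharp=\tfrac12\Re\Omega+(Z'-W')\wedge\eta=\tfrac12\Re\Omega+\big(\tfrac12\d k'-P'+Q'\big)\wedge\eta\ .
\]
By \eqref{eq:sharp}, we obtain
\[
T=2P^\sharp-2Q^\sharp+2(P'+Q')\wedge(Z''-W'')+\Re\Omega+\d k'\wedge\eta\ .
\]
Since $\d u=2(P'+Q')$ and $\d(Z''-W'')=-\Re\Omega$, this is
\begin{equation}\label{eq:T1}
T=-\Lambda+\d\big(u(Z''-W'')\big)+\Re\Omega+\d k'\wedge\eta\ .
\end{equation}

We next use $\Gamma_\pm=K_\pm+N_\pm$ and $K_\pm^\sharp=\pm\frac14\nu$. By \eqref{eq:sharp}, we have $\Gamma_\pm^\sharp=\pm\frac14\nu+2\Gamma_\pm'\wedge N_\pm''-N_\pm^\sharp$. Hence
\begin{equation}\label{eq:T2}
T=\nu-2\big(N_+^\sharp-N_-^\sharp\big)+2\Gamma_+'\wedge\d k''+2\,\d k'\wedge N_-''\ .
\end{equation}
As $2\Gamma_+'=\d\log y_++2N_+'$, equations \eqref{eq:T1} and \eqref{eq:T2} give
\begin{align*}
\Lambda-2\big(N_+^\sharp-N_-^\sharp\big)={}&(\Re\Omega-\nu)+\d\big(u(Z''-W'')\big)\\
&+\d\big(k'(\eta-2N_-'')+2k''N_+'\big)+\d k''\wedge\d\log y_+\ .
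\end{align*}

The first term on the right has integral $0$ by Proposition \ref{pro:deficit}. The second and third have integral $0$ by Stokes' formula, which applies by Lemmas \ref{lem:L1} and \ref{lem:L2}. The last term is integrable, because all the others are. In the coordinate $\zeta_+=x+iy$ it equals $y^{-1}\partial_xk''\,\d x\wedge\d y$. Since $k''$ tends to $0$ at both ends of every horizontal line, its integral vanishes by Fubini's theorem. Thus $\Re\cS(U)=\frac\pi2I^L(\varphi)$.
\end{proof}

\subsection{Comparison with the renormalized area}

\begin{proposition}\label{pro:small}
Let $\Sigma$ be either the maximal surface of a Weil--Petersson homeomorphism or a closed surface $\Sigma_{X,Y}$, and let $U$ be the welding solution. Then $\Re\cS(U)\leq\cA(\Sigma)$, with equality if and only if $\lambda=0$. Moreover, there are universal positive constants $\epsilon_0$ and $C$ such that, if $\sup\lambda\leq\epsilon_0$, then
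\[
\Re\cS(U)\geq\big(1-C\sup\lambda^2\big)\,\cA(\Sigma)\ .
\]
\end{proposition}

\begin{proof}
By \eqref{eq:lav} we have $0<(1-u)e^u\leq1$. Both integrands in \eqref{eq:deficit} are therefore nonnegative. If they vanish, then $e^U=1$, and \eqref{eq:liouville} gives $m=\nu$, that is, $\lambda=0$. The converse is clear.

By Lemma \ref{lem:compact}, if $\epsilon_0$ is small then $e^U$ is uniformly close to $1$. We may thus assume that $|U|\leq\frac14$, so that $\Re\big(\bar U(e^U-1)\big)\geq\frac12|U|^2$. Integrating \eqref{eq:liouville} against $\bar U$ and using \eqref{eq:coercive}, we get
\[
\int\big(|U_\alpha|^2+|U_\beta|^2\big)\nu+\frac12\int|U|^2m\leq2\int|U|\,\lambda^2\vol_\Sigma\ .
\]
By the Cauchy--Schwarz inequality, the left-hand side is at most $C\int\lambda^4\vol_\Sigma$. Since $1-(1-u)e^u\cos\theta=O(|U|^2)$, the same bound holds for \eqref{eq:deficit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:B}]
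The inequality and its equality case follow from Theorem \ref{theo:A} and Proposition \ref{pro:small}, since totally geodesic spacelike planes are bounded by graphs of M\"obius maps. By \cite{Sep}, $\sup\lambda$ tends to $0$ with the crossratio norm of $\varphi$. Along a sequence of non-M\"obius diffeomorphisms converging smoothly to the identity, the ratio $I^L/\cA$ therefore tends to $2/\pi$.
\end{proof}

\section{The renormalized volume}

\subsection{Preliminaries}\label{ss:VR}
Let $M$ be the quasi-Fuchsian manifold with conformal boundary $X\sqcup\overline Y$, and let $D_\pm$ be the components of its domain of discontinuity. The corresponding homeomorphism $\varphi$ conjugates the holonomies of $X$ and $Y$, and its maximal disk covers $\Sigma_{X,Y}$.

Let $\phi_\pm$ be the Schwarzian derivatives of $f$ and $g$, viewed as quadratic differentials on $D_\pm$. In particular $\phi_+=-2(\rho_{zz}-\rho_z^2)$, where $\rho=\rho_+$. Let $\Vert\phi_\pm\Vert=e^{-2\rho_\pm}|\phi_\pm|$, and let $s_\pm$ be the integral of $\Vert\phi_\pm\Vert^2$ over the quotient surface for the hyperbolic area. We use the following facts from \cite{KS08,Sch,TT03,BBB}, in the normalization of \cite{BBB}.

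\begin{enumerate}
\item The two ends of $M$ are foliated by the equidistant Epstein surfaces of the metrics $e^{2r+2\rho_\pm}$, for $r\geq r_0$. Their area density with respect to the hyperbolic area is $j=\cosh^2r-e^{-2r}\Vert\phi_\pm\Vert^2$. Their areas are thus
\begin{equation}\label{eq:areas}
A_\pm(r)=\frac a2+\frac a4\,e^{2r}+\Big(\frac a4-s_\pm\Big)e^{-2r}\ .
\end{equation}
\item If $M_r$ is the compact region between the two leaves of parameter $r$, then
\begin{equation}\label{eq:VR}
V_R=\vol(M_r)-\tfrac14\big(A_+'(r)+A_-'(r)\big)-ar\ .
\end{equation}
\item The function $V_R$ is nonnegative. When $X$ varies in the direction of a Beltrami differential $\mu$,
\begin{equation}\label{eq:dVR}
\d V_R(\mu)=\Re\int_X\phi_+\mu\ \d x\,\d y\ .
\end{equation}
In particular, the Weil--Petersson gradient of $V_R(\cdot,Y)$ has norm $\sqrt{s_+}$.
\end{enumerate}

\subsection{The renormalized volume as a period}

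\begin{proof}[Proof of Theorem \ref{theo:C}]
Consider on $D_+\times D_-$ the invariant $2$-form
\[
\Lambda_0=\Re(2i\,P\wedge Q)-\tfrac12\,u\,(\omega_+-\omega_-)\ .
\]
By \eqref{eq:dP}, $\d(2iP\wedge Q)=\omega_+\wedge Q-P\wedge\omega_-$. The real part of this form is $\frac12\d u\wedge(\omega_+-\omega_-)$, so $\Lambda_0$ is closed. Its integral $\Pi(X,Y)$ over the quotient of the graph of an equivariant diffeomorphism $D_+\to D_-$ is therefore independent of the diffeomorphism. Using the graph $\Sigma$ and the identity $\int(e^Um-\nu)=0$, we get $\Pi=\Re\cS(U)$. Both $\Pi$ and $V_R$ vanish when $X=Y$. It is thus enough to show that $\d\Pi=2\,\d V_R$ when $X$ varies.

Represent $Y$ by a fixed hyperbolic metric on $S$. Represent the variation of $X$ by a path of hyperbolic metrics whose derivative is the traceless tensor given by a harmonic Beltrami differential $\mu$, so that $\mu_z=-2\rho_z\mu$. We use the graph of the identity of $S$ and regard all forms as forms on the universal cover of $S$. Let $\delta$ denote the first variation. Then $\delta\omega_\pm=0$. Write $\delta z=v(z)$ and $\delta w=v(w)$, where $v_{\bar z}=\mu$ on $D_+$ and $v$ is holomorphic on $D_-$. Put
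\[
\ell=v_z+v_w-2\,\frac{v(z)-v(w)}{z-w}\ .
\]
Then
\begin{equation}\label{eq:deltaOmega}
\delta\Omega=\ell\,\Omega-2i\mu\,\frac{\d\bar z\wedge\d w}{(z-w)^2}\ .
\end{equation}
Since $\Omega$ vanishes nowhere on the graph, this shows that $\ell$ descends to $S$.

From $\delta\omega_+=0$ we get $\delta\rho=-\Re v_z$. Consider the unit coframe $e^{\rho+i\psi}\d z$, with $\psi=0$ initially and $\delta\psi=-\Im v_z$. Its variation is $e^\rho\mu\,\d\bar z$, and harmonicity gives
\[
\d(e^\rho\mu\,\d\bar z)=(\bar\partial\rho-\partial\rho)\wedge e^\rho\mu\,\d\bar z\ .
\]
So its connection form, which is $2\Im\Gamma_++\d\psi$ as in \eqref{eq:connection}, has zero variation. As $\Re\Gamma_+=-\frac12\d\rho$, we find $\delta\Gamma_+=\frac12\d v_z$. Likewise $\delta\Gamma_-=\frac12\d v_w$. Therefore
\[
\delta u=\Re\ell\ ,\qquad\delta P+\delta Q=\tfrac12\,\d\ell\ .
\]
Differentiating $P\wedge\d z=0$ and $Q\wedge\d w=0$ gives $P\wedge\delta P=\mu u_z^2\,\d z\wedge\d\bar z$ and $Q\wedge\delta Q=0$. Hence
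\[
\delta(2iP\wedge Q)=i\,\d\ell\wedge(Q-P)-4\mu u_z^2\ \d x\wedge\d y\ .
\]
Integrating by parts and using \eqref{eq:dP}, we obtain
\begin{equation}\label{eq:deltaPi}
\delta\Pi=-\Re\int_S\big(\ell\,\Omega+4\mu u_z^2\ \d x\wedge\d y\big)\ .
\end{equation}

Finally, $u_z=-(z-w)^{-1}-\rho_z$ satisfies $u_{zz}-2\rho_zu_z=u_z^2+\frac12\phi_+$. The invariant $1$-form $\mu u_z\,\d\bar z$ thus has differential
\[
\mu\big(u_z^2+\tfrac12\phi_+\big)\,\d z\wedge\d\bar z+\mu\,\frac{\d\bar z\wedge\d w}{(z-w)^2}\ ,
\]
whose integral vanishes. By \eqref{eq:dP}, $\int\Omega=a$ is constant. So \eqref{eq:deltaOmega} gives
\[
\int_S\ell\,\Omega=-\int_S\mu\,(4u_z^2+2\phi_+)\ \d x\wedge\d y\ .
\]
With \eqref{eq:deltaPi} and \eqref{eq:dVR}, this yields $\delta\Pi=2\,\d V_R(\mu)$.
\end{proof}

\section{The Weil--Petersson distance}

\subsection{An isoperimetric comparison}
We keep the notation of paragraph \ref{ss:VR}. Let $E_r^-$ be the part of the end facing $\overline Y$ that lies beyond the leaf of parameter $r$, and let $E_r^+=E_r^-\cup M_r$. A set $E$ of finite perimeter is {\em admissible} if $E_r^-\subset E\subset E_r^+$ for some $r$. Admissible sets have a signed volume $V(E)$, defined up to an additive constant by $V(E)-V(E')=\int(\mathbf 1_E-\mathbf 1_{E'})$. Since $A_\pm''=4A_\pm-2a$, equation \eqref{eq:VR} allows us to fix this constant so that
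\begin{equation}\label{eq:volumes}
V(E_r^\pm)=\pm\Big(\frac{V_R}2+\frac{ar}2+\frac{A_\pm'(r)}4\Big)\ .
\end{equation}

Let $c=\frac a2e^{-2V_R/a}$, so that $0<c\leq\frac a2$. Define an even function $\Phi$ on $\mathbb R$ by
\[
\Phi\Big(\frac{at}2+\frac c2\sinh2t\Big)=\frac a2+c\cosh2t\ .
\]
Differentiating, we find $|\Phi'|<2$ and
\begin{equation}\label{eq:model}
\Phi\Phi''+\Phi'^2=4-\frac{2a}\Phi\ ,\qquad\Phi''=\frac{2a\Phi-a^2+4c^2}{\Phi^3}\leq\frac{2a}{\Phi^2}\ .
\end{equation}
We study the functional $\cF(E)=\Per(E)-\Phi(V(E))$. Put $\epsilon_\pm=\frac a4-s_\pm-\frac{c^2}a$ and $t=r+V_R/a$. Equations \eqref{eq:areas} and \eqref{eq:volumes} become
\[
A_\pm(r)=\frac a2+c\cosh2t+\epsilon_\pm e^{-2r}\ ,\qquad\pm V(E_r^\pm)=\frac{at}2+\frac c2\sinh2t-\frac{\epsilon_\pm}2e^{-2r}\ .
\]
Since $|\Phi'|<2$, the mean value theorem gives
\begin{equation}\label{eq:ends}
\cF(E_r^\pm)=\gamma_\pm(r)\,\epsilon_\pm\,e^{-2r}\ ,\qquad\text{with }0<\gamma_\pm(r)<2\ .
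\end{equation}

\begin{lemma}\label{lem:large}
For every $\epsilon>0$, the signed volume is bounded on the set of admissible $E$ with $\cF(E)\leq-\epsilon$.
\end{lemma}

\begin{proof}
By \eqref{eq:ends} and symmetry, it is enough to show that $V(E)=V(E_R^+)$ implies $\Per(E)\geq A_+(R)-o(1)$ as $R$ goes to infinity.

We work in the end facing $X$, where $2j-\partial_rj=1+(1-4\Vert\phi_+\Vert^2)e^{-2r}$. Increasing $r_0$, we may assume that $0<\partial_rj\leq2j-\frac12$. Let $j_0=j(\cdot,r_0)$. Let $\psi(r)$ decrease from $1$ at $r_0$ to $0$ at some $r_1$, slowly enough that $|\psi'|j_0\leq\frac14$, and vanish after $r_1$. The vector field $\xi=(1-\psi j_0/j)\,\partial_r$, extended by $0$ to $M$, is Lipschitz and has norm at most $1$. On the end we have
\[
\Div\xi\leq2-\frac1{4j}\ ,\qquad\text{and}\qquad\Div\xi=2\tanh r+O(e^{-4r})\ \text{ for }r\geq r_1\ .
\]
For $R\geq r_1$, the divergence theorem and the equality of signed volumes give
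\[
\Per(E)-A_+(R)\geq\int\big(\mathbf 1_E-\mathbf 1_{E_R^+}\big)\big(\Div\xi-2\tanh R\big)\ .
\]
Fix a large $r_2$. For $R$ large, the integrand is nonnegative on $E_{r_2}^+$. Beyond $r_2$ it can be negative only where $|\tanh r-\tanh R|\leq Ce^{-4r}$, which forces $|r-R|\leq C'e^{-2R}$. This region has bounded volume, and the integrand is $O(e^{-4R})$ on it. The result follows.
\end{proof}

\begin{proposition}\label{pro:iso}
Every admissible set satisfies $\cF(E)\geq0$.
\end{proposition}

\begin{proof}
Assume that $\inf\cF<0$. By Lemma \ref{lem:large}, the signed volume is bounded along a minimizing sequence, and hence so is the perimeter.

We first show that the infimum is attained. Let $n_R$ be the infimum of $\Div\partial_r$ over $\{r\geq R\}$ in both ends, so that $n_R$ tends to $2$. Replace $E$ by $(E\cap E_R^+)\cup E_R^-$, and let $v$ be the volume of the symmetric difference. By the divergence theorem, the perimeter decreases by at least $n_Rv$. In particular $v$ is bounded, and the signed volumes stay in a compact interval independent of $R$. On this interval $|\Phi'|\leq n_R$ for $R$ large, and then the replacement does not increase $\cF$. We may thus assume that the sequence lies between $E_R^-$ and $E_R^+$. Compactness of sets of bounded perimeter gives a minimizer $E$ of $\cF$ among all admissible sets.

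This set minimizes perimeter under compactly supported changes preserving volume. Its boundary is therefore a smooth closed surface \cite{Mor}. Move $\partial E$ at unit speed along its outer normal, and let $A(t)$ be the area at time $t$. The signed volume has derivative $A(t)$. The first variation of $\cF$ shows that the sum of the principal curvatures is the constant $\Phi'=\Phi'(V(E))$.

As $|\Phi'|<2$, no component of $\partial E$ is a sphere. Indeed, a sphere would lift to $\mathbf H^3$, and at a point farthest from an origin this sum would exceed $2$ in absolute value. Since $\partial E$ is homologous to $S$, one component maps to $S$ with nonzero degree, and its genus is at least that of $S$. Hence $\chi(\partial E)\leq\chi(S)$. The Gauss equation and the Gauss--Bonnet formula give, at $t=0$,
\[
A''=4A+4\pi\chi(\partial E)\leq4A-2a\ .
\]
On the other hand, minimality gives $A''\geq\Phi''A^2+\Phi'^2A$. Combining these two inequalities with the first equation of \eqref{eq:model}, we get
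\[
(\Phi-A)\,\Phi''\geq\frac{2a}A-\frac{2a}\Phi\ .
\]
Since $\cF(E)<0$, we have $0<A<\Phi$. Thus $\Phi''\geq2a/(A\Phi)>2a/\Phi^2$, which contradicts \eqref{eq:model}.
\end{proof}

\begin{proof}[Proof of the first inequality of Theorem \ref{theo:D}]
Proposition \ref{pro:iso} and \eqref{eq:ends} give $\epsilon_+\geq0$, that is,
\[
s_+\leq\frac a4\Big(1-e^{-4V_R/a}\Big)\ .
\]
By \eqref{eq:dVR}, the function $F=\exp(2V_R(\cdot,Y)/a)$ on Teichm\"uller space thus satisfies $a\Vert\nabla F\Vert^2\leq F^2-1$. Moreover $F(Y)=1$. Integrating along a path of length $L$ from $Y$ to $X$ gives $F(X)\leq\cosh(L/\sqrt a)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:E}]
The volume of the mapping torus is the limit of $\frac1{2n}V_R(\psi^{-n}X,\psi^nX)$, by \cite{BB,KM} and the comparison of $V_R$ with the volume of the convex core \cite{Sch}. The first inequality of Theorem \ref{theo:D} gives $V_R\leq\frac12\sqrt a\,d_\WP$, and the triangle inequality concludes the proof.
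\end{proof}

\subsection{The area of the maximal surface}
For a point $X'$ of Teichm\"uller space, let $\cH$ and $\cL$ be the holomorphic and antiholomorphic energy densities of the harmonic map from $X'$ to $X$ homotopic to the identity, for the hyperbolic metrics. Let $q$ be its Hopf differential, and put
\[
\mathcal E(X')=\frac1a\int_{X'}(\cH+\cL)\ .
\]
We recall the following facts from \cite{Tro,Wolf}. The function $\mathcal E$ is smooth and proper, with differential $\mu\mapsto-\frac4a\Re\int q\mu$. It is at least $1$, with equality only at $X$. Moreover $\cH>0$, and
\[
\Vert q\Vert^2=\cH\cL\ ,\qquad\int(\cH-\cL)=a\ ,\qquad\Delta\log\cH=2(\cH-\cL-1)\ .
\]

\begin{lemma}\label{lem:energy}
We have $\cosh\big(2\,d_\WP(X',X)/\sqrt a\big)\leq\mathcal E(X')$.
\end{lemma}

\begin{proof}
Multiplying the last equation by $\cH$ and integrating by parts gives $\int\cH\cL\geq\int(\cH^2-\cH)$. The mean value of $\cH$ is $\frac12(\mathcal E+1)$. The Cauchy--Schwarz inequality then gives $\int\Vert q\Vert^2\geq\frac a4(\mathcal E^2-1)$, that is,
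\[
\Vert\nabla\mathcal E\Vert\geq\frac2{\sqrt a}\sqrt{\mathcal E^2-1}\ .
\]
The downward gradient line starting at $X'$ stays in a compact set, and by this inequality its length is at most $\frac12\sqrt a\,\operatorname{arccosh}\mathcal E(X')$. It converges to a critical point. There $\mathcal E=1$, so this point is $X$.
\end{proof}

\begin{proof}[Proof of the second inequality of Theorem \ref{theo:D}]
Let $X'$ be the conformal structure of $\Sigma_{X,Y}$. The two Gauss maps descend to harmonic maps from $X'$ to $X$ and to $Y$. Each has energy
\[
\int m=\int\nu+\cA(\Sigma_{X,Y})=a+\cA(\Sigma_{X,Y})\ .
\]
By Lemma \ref{lem:energy}, both $X$ and $Y$ lie within distance $\frac12\sqrt a\,\operatorname{arccosh}\big(1+\cA(\Sigma_{X,Y})/a\big)$ of $X'$. The triangle inequality concludes the proof.
\end{proof}

\end{document}
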